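# Murphy's law, up to nilpotents, for smooth curves on every threefold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any smooth projective threefold over an algebraically closed field. We prove that every singularity of finite type over $\mathbb Z$ occurs on the Hilbert scheme of smooth connected curves in $X$, up to smooth parameters and a nilpotent thickening. For $\mathbb P^3$ the result also holds in mixed characteristic. It follows that this Hilbert scheme always has infinitely many generically non-reduced components, and that in every positive characteristic there are smooth curves in $\mathbb P^3$ that do not lift to characteristic zero as embedded curves. On Calabi–Yau threefolds the nilpotent thickening cannot be removed. On varieties of dimension at least four, in characteristic zero, it can.

## 1. Introduction

Let $k$ be an algebraically closed field. For a smooth projective variety $X$, let $\operatorname{Hilb}^{sc}X$ be the Hilbert scheme of smooth connected curves in $X$. We ask how singular this scheme can be when $X$ is fixed.

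### Previous results

Mumford [M] found a generically non-reduced component of $\operatorname{Hilb}^{sc}\mathbb P^3$. Many more have been found since; see for instance [K, Da].

Mukai and Nasu [MN] constructed such components on a class of uniruled threefolds. Their hypothesis is that $X$ contains a smooth surface $S$ with $p_g(S)=h^1(N_{S/X})=0$, and that $S$ contains a $(-1)$-curve whose normal bundle in $X$ is globally generated. Nasu [N1] treated prime Fano threefolds, completing the case of Fano threefolds of Picard rank one in characteristic zero. For recent examples in $\mathbb P^5$, see [N2].

Say that two complete local rings have the same *singularity type* if they become isomorphic after adjoining power series variables. A moduli space satisfies *Murphy's law* if every singularity type of finite type over $\mathbb Z$ occurs on it. Vakil [V] proved Murphy's law for smooth curves in projective spaces, where the dimension of the projective space depends on the singularity. He asked whether it holds for curves in $\mathbb P^3$ [V, §2].

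### New results

We work in either of two settings.

* **(a)** $\Lambda=k$, and $\mathcal X=X$ is any smooth connected projective threefold over $k$.
* **(b)** $k$ has positive characteristic, $\Lambda=W(k)$ is its ring of Witt vectors, and $\mathcal X$ is smooth and projective over $\Lambda$. Its special fibre $X$ is a connected threefold with $H^1(X,\mathcal O_X)=0$.

**Theorem A.** *Let $Z$ be a scheme of finite type over $\mathbb Z$ and let $z\in Z(k)$. There exist a smooth connected curve $C\subset X$, an integer $s\ge0$, and a surjection of $\Lambda$-algebras*
$$\widehat{\mathcal O}_{\operatorname{Hilb}(\mathcal X/\Lambda),[C]}\longrightarrow \widehat{\mathcal O}_{Z_\Lambda,z}[[t_1,\dots,t_s]]$$
*whose kernel is nilpotent.*

**Corollary 1.** *For every smooth projective threefold $X$ over $k$ and every $(Z,z)$ as above, the singularity type of $((Z_k)_{\rm red},z)$ occurs on $(\operatorname{Hilb}^{sc}X)_{\rm red}$.*

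**Corollary 2.** *For every smooth projective threefold $X$ over $k$ and every $b\geq1$, there is an irreducible component $V$ of $\operatorname{Hilb}^{sc}X$ such that*
$$h^0(C,N_{C/X})\ge \dim V+b\qquad\text{for all }[C]\in V.$$
*In particular, $\operatorname{Hilb}^{sc}X$ has infinitely many generically non-reduced components.*

**Corollary 3.** *Let $p$ be a prime, $k=\overline{\mathbb F}_p$, and $b\ge1$. There is a smooth connected curve $C\subset\mathbb P^3_k$ that lifts, as an embedded curve, to $W(k)/p^b$, but to no local domain of characteristic zero. In particular, $\operatorname{Hilb}^{sc}\mathbb P^3_{\mathbb Z}$ has irreducible components lying entirely in characteristic $p$.*

Corollary 2 removes all hypotheses on the threefold and on the characteristic from the existence statements of [MN, N1]. Lifting problems for curves are discussed in [EH, §3]. Vakil's theorem gives non-liftable smooth curves in projective spaces of large dimension; I know of no earlier example in $\mathbb P^3$.

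Two complements clarify the role of the nilpotents.

**Proposition B.** *Let $X$ be a smooth complex projective threefold with $\omega_X\cong\mathcal O_X$ and $H^1(\mathcal O_X)=0$. The singularity type of the node $xy=0$ does not occur on $\operatorname{Hilb}^{sc}X$.*

**Theorem C.** *Let $\operatorname{char}k=0$, and let $X$ be any smooth projective variety of dimension at least $4$. For every $(Z,z)$ as above, the singularity type of $(Z_k,z)$ occurs on $\operatorname{Hilb}^{sc}X$.*

Thus "nilpotent" cannot be replaced by "zero" in Theorem A. For the particular threefold $\mathbb P^3$, Theorem A answers Vakil's question up to nilpotents. I do not determine whether the kernel can be made zero in that case.

### Outline

As in [V], the starting point is Mnëv's universality theorem. In §3 we encode $(Z,z)$ in the equisingular deformations of a reducible curve $\Gamma\subset X$ with triple points. In §4 we take a surface $S$ whose double curve is $\Gamma$, and a smooth curve $C\subset S$ of very large degree that crosses $\Gamma$ many times.

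The main step is §5. We show that in any deformation of $C$ over a discrete valuation ring, the surface, its double curve and its triple points all deform with $C$. The double curve survives because otherwise each crossing would produce a separate solution of a system of equations whose degree is independent of $C$.

## 2. Preliminaries

Fix a very ample bundle $\mathcal O(1)$ on $\mathcal X$. After replacing it by a power, Serre vanishing and duality give
$$H^1(X,\mathcal O(n))=H^2(X,\mathcal O(n))=0\qquad(n\ne0).\tag{1}$$
Degrees are taken with respect to $\mathcal O(1)$, and $\delta=\deg X$.

The letter $A$ denotes an Artin local $\Lambda$-algebra with residue field $k$, and $X_A=\mathcal X\otimes_\Lambda A$. All functors of $A$ in §§2–6 are prorepresentable, and $\mathcal O(F)$ denotes the ring prorepresenting $F$. A morphism $F\to G$ is smooth exactly when $\mathcal O(F)$ is a power series ring over $\mathcal O(G)$.

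We write $\widehat Z$ for the functor prorepresented by $\widehat{\mathcal O}_{Z_\Lambda,z}$, and $H_C$ for the functor of embedded deformations of $C$.

Let $\Pi(A)$ be the set of line bundles on $X_A$ deforming $\mathcal O_X$, up to isomorphism. By twisting, $\Pi$ also classifies deformations of each $\mathcal O_X(n)$. We have:
$$\mathcal O(\Pi)_{\rm red}\text{ is a power series ring over }\Lambda.\tag{2}$$
In setting (a) this holds because the reduced Picard scheme is smooth. In setting (b), $\mathcal O(\Pi)=\Lambda$.

We often use the following consequences of base change, for a coherent sheaf $\mathcal F$ on $X_A$ flat over $A$. If $H^i(\mathcal F\otimes k)=0$, then $H^i(\mathcal F)=0$. If $H^1(\mathcal F\otimes k)=0$, then $H^0(\mathcal F)$ is free and commutes with base change.

**Lemma 2.1.** *Let $\nu:Y\to X$ be a morphism from a smooth connected projective variety. Suppose that $\nu^*$ is bijective on $H^1(\mathcal O)$ and injective on $H^2(\mathcal O)$. Let $Y_A\to X_A$ be a deformation of $\nu$, and let $M$ be a line bundle on $X$. Then pullback is a bijection from deformations of $M$ on $X_A$ to deformations of $\nu^*M$ on $Y_A$. The same holds for projective deformations over a complete discrete valuation ring.*

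*Proof.* Across a small extension, the obstruction to lifting a line bundle lies in $H^2(\mathcal O)$, and the lifts form a torsor under $H^1(\mathcal O)$. Both are compatible with pullback, so we may induct on the length of $A$. The last assertion follows from Grothendieck's existence theorem. ∎

A *configuration* consists of distinct points $q_1,\dots,q_r\in\mathbb P^N(k)$ and a set $T$ of three-element subsets of $\{1,\dots,r\}$, each indexing three collinear points. It is *connected* if any two indices are joined by a chain of overlapping triples. Let $\operatorname{Conf}_N(A)$ be the set of lifts of the $q_j$ to $\mathbb P^N(A)$ for which the triples in $T$ remain collinear.

We use Mnëv's theorem in the form proved by Lee and Vakil [LV, §§1–2]:

> For every point of a scheme $Z$ of finite type over $\mathbb Z$, there is a smooth morphism from an incidence scheme to $Z$ whose image contains that point.

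An incidence scheme parametrizes distinct labelled points and lines in $\mathbb P^2_{\mathbb Z}$ with prescribed incidences and non-incidences. Four of the points are fixed as the standard frame, and every line contains at least three of the points.

**Lemma 2.2.** *There is a connected configuration in $\mathbb P^2_k$ such that, for every linear embedding $\mathbb P^2_k\subset\mathbb P^N_k$, the functor $\operatorname{Conf}_N$ is smooth over $\widehat Z$.*

*Proof.* Choose a $k$-point above $z$ of an incidence scheme smooth over $Z$. Take its labelled points, and all triples lying on a labelled line. Each line is determined by any two of its points. So $\operatorname{Conf}_2$ is the product of the completions of the incidence scheme and of $\mathrm{PGL}_3$, and is smooth over $\widehat Z$.

Now add three general points $o,o',o''$. For each old point $q_j$, add a general point $a_j$ of the line $oo'$, and the intersection $b_j$ of the lines $oo''$ and $a_jq_j$. Add the triples
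$$\{o,o',a_j\},\qquad\{o,o'',b_j\},\qquad\{a_j,b_j,q_j\}.$$
The points are distinct and the configuration is connected. In a deformation in $\mathbb P^2$, the points $o,o',o''$ are free, each $a_j$ moves freely on a line, and each $b_j$ is determined. So we have only added smooth parameters.

In a deformation in $\mathbb P^N$, all points lie in the plane spanned by $o,o',o''$. Hence $\operatorname{Conf}_N$ is the product of $\operatorname{Conf}_2$ with a completion of the Grassmannian of planes. ∎

## 3. Encoding a singularity in a curve with triple points

A *jointed curve* is a union $\Gamma=\bigcup_j\Gamma_j\subset X$ of smooth connected projective curves such that every singular point lies on exactly three of them, with linearly independent tangents. We call the singular points *joints* and denote their set by $P$.

Let $\operatorname{Eq}_\Gamma(A)$ be the set of collections consisting of

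* a deformation $\Gamma_{j,A}\subset X_A$ of each $\Gamma_j$, and
* a lift $p_A\in\mathcal X(A)$ of each joint $p$, lying on $\Gamma_{j,A}$ whenever $p\in\Gamma_j$.

At a joint there are formal coordinates over $A$ in which the three branches are the coordinate axes. Indeed, take coordinates centred at $p_A$ and parametrizations $\gamma_1,\gamma_2,\gamma_3$ of the branches with $\gamma_i(0)=0$. Then $(x,y,z)\mapsto\gamma_1(x)+\gamma_2(y)+\gamma_3(z)$ is a formal automorphism.

**Proposition 3.1.** *There are a jointed curve $\Gamma\subset X$ and an integer $r$ such that $\operatorname{Eq}_\Gamma$ is smooth over $\widehat Z\times\Pi^{r+1}$.*

*Proof.* **Construction.** Take the configuration $(q_1,\dots,q_r;T)$ of Lemma 2.2 and a general linear embedding of its plane in $|\mathcal O_X(1)|$. Let $D_j$ be the divisor corresponding to $q_j$. Each pair $D_i,D_j$ is a general pair of hyperplane sections. So the $D_j$ are smooth connected surfaces, and any two meet transversally in a connected curve of degree $\delta$.

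For $\tau=\{a,b,c\}\in T$, the surfaces $D_a,D_b,D_c$ lie in a pencil. Let $B_\tau$ be its base curve. Choose pairwise disjoint sets $P_\tau\subset B_\tau$ of $\delta+1$ points each, and put
$$P=\bigcup_\tau P_\tau,\qquad P_j=\bigcup_{\tau\ni j}P_\tau .$$
At each $p\in P_\tau$ choose independent tangent lines, one to each of $D_a,D_b,D_c$. For example, take the third tangent to $B_\tau$ and the first two not tangent to it.

Fix $e\gg0$, so that in particular $H^1(D_j,\mathcal I_{P_j}(e))=0$. We choose $\Gamma_1,\dots,\Gamma_r$ in turn. Let $\Gamma_j$ be general among the members of $|\mathcal O_{D_j}(e)|$ that pass through $P_j$ with the chosen tangents. By Bertini's theorem it is smooth and connected, and it avoids any prescribed finite set disjoint from $P_j$.

For $i<j$ the set $\Gamma_i\cap D_j$ is finite, since $\Gamma_i$ is irreducible of degree $e\delta>\delta$. We may therefore assume that $\Gamma_j$ avoids $P\setminus P_j$ and meets the earlier curves only in $P_j$. Then $\Gamma=\bigcup\Gamma_j$ is a jointed curve with joints $P$.

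**Deformations.** Fix an ordering $(a,b,c)$ of each triple. Define two functors:

* $F(A)$ consists of deformations $D_{j,A}$ of the $D_j$ and lifts $p_A$ of the joints, with $p_A\in D_{j,A}$ for $p\in P_j$.
* $G(A)$ consists of deformations $D_{j,A}$ with $D_{a,A}\cap D_{b,A}\subset D_{c,A}$ for every triple.

We construct smooth morphisms $\operatorname{Eq}_\Gamma\to F\times\Pi^r$ and $F\to G$, and an isomorphism $G\cong\operatorname{Conf}_N\times\Pi$, where $N=\dim|\mathcal O_X(1)|$. By Lemma 2.2 this proves the proposition.

*The morphism $\operatorname{Eq}_\Gamma\to F\times\Pi^r$.* Each $\Gamma_{j,A}$ lies on a unique deformation $D_{j,A}$ of $D_j$. This is the usual Hilbert-flag argument [K]. Across a small extension, a local equation of the surface lifts inside the ideal of the curve. The resulting local lifts of the surface form a torsor under
$$N_{D_j/X}(-\Gamma_j)=\mathcal O_{D_j}(1-e),$$
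and this sheaf has $H^0=H^1=0$ by (1).

By (1), Lemma 2.1 applies to $D_j\subset X$. So $\mathcal O_{D_{j,A}}(\Gamma_{j,A})$ is the restriction of a unique deformation $M_j$ of $\mathcal O_X(e)$. This defines the morphism.

The curve $\Gamma_{j,A}$ is cut out by a section of $M_j|_{D_{j,A}}$ vanishing at the points $p_A$, $p\in P_j$. Since $H^1(D_j,\mathcal I_{P_j}(e))=0$, such a section lifts whenever the surface, the points and the line bundle are lifted. So the morphism is smooth.

*The morphism $F\to G$.* Take an element of $F(A)$. The curve $B_{\tau,A}=D_{a,A}\cap D_{b,A}$ is smooth over $A$. On it, the equation of $D_{c,A}$ is a section of a line bundle of degree $\delta$ that vanishes on $\delta+1$ disjoint sections. It is therefore zero. So forgetting the points defines $F\to G$. This morphism is smooth, because the points are arbitrary sections of the smooth curves $B_{\tau,A}$.

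*The functor $G$.* Take an element of $G(A)$. Let $L_j=\mathcal O(D_{j,A})$, with defining section $s_j$. The Koszul complex of $s_a,s_b$ and the vanishing of $H^1(X,\mathcal O(-1))$ give
$$s_c=\alpha s_a+\beta s_b,\qquad \alpha\in H^0(L_c\otimes L_a^{-1}),\quad\beta\in H^0(L_c\otimes L_b^{-1}).$$
Over $k$, both $\alpha$ and $\beta$ are nonzero constants, because $q_a,q_b,q_c$ are distinct. So they are isomorphisms of line bundles. By connectedness, all the $L_j$ are isomorphic to a single deformation $L$ of $\mathcal O_X(1)$. The $D_{j,A}$ are then points of $|L|$ with the prescribed collinearities. Conversely, any such data give an element of $G(A)$.

Since $H^1(\mathcal O_X(1))=0$, the spaces $|L|$ form a trivial projective bundle over $\Pi$. Thus $G\cong\operatorname{Conf}_N\times\Pi$. ∎

## 4. From a jointed curve to a smooth curve

**Theorem 4.1.** *Let $\Gamma\subset X$ be any jointed curve. There exist a smooth connected curve $C\subset X$, a functor $Q$ smooth over $\operatorname{Eq}_\Gamma\times\Pi^2$, and a morphism $Q\to H_C$ such that $\mathcal O(H_C)\to\mathcal O(Q)$ is surjective with nilpotent kernel.*

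In this section we construct $C$ and $Q$ and prove surjectivity. Nilpotence is proved in §5.

### 4.1. A surface with double curve $\Gamma$

Put $I=\bigcap_j\mathcal I_{\Gamma_j}$ and $I^{(2)}=\bigcap_j\mathcal I_{\Gamma_j}^2$. Define $I_A$ and $I_A^{(2)}$ in the same way for an element of $\operatorname{Eq}_\Gamma(A)$. At a joint, in coordinates for which the branches are the axes,
$$I_A=(xy,yz,zx),\qquad I_A^{(2)}=(xyz,\ x^2y^2,\ y^2z^2,\ z^2x^2).\tag{3}$$
So these ideals and their quotient rings are flat over $A$ and commute with base change.

Choose $d_0>0$ with $I(d_0)$ globally generated. Then choose $d>2d_0$ so large that $I^{(2)}(d)$ is globally generated and
$$H^1(I^{(2)}(d))=0,\qquad H^i(I\otimes\omega_X(d))=0\quad(i>0).\tag{4}$$
Let $f\in H^0(I^{(2)}(d))$ be general, and let $S$ be its zero scheme.

Near a point of $\Gamma\setminus P$, write
$$I=(x,y),\qquad f=\alpha x^2+\beta xy+\gamma y^2.$$
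The induced quadratic form on the normal bundle is a general section of a globally generated bundle of rank three on a curve. So it is nowhere zero, and $\beta^2-4\alpha\gamma\neq0$ outside a finite set. Call a point of $\Gamma\setminus P$ *ordinary* if this discriminant is nonzero there. At an ordinary point, Hensel's lemma factors the form, and gives formal coordinates with
$$f=xy,\qquad I=(x,y).\tag{5}$$

At a joint there are formal coordinates with
$$f=xyz,\qquad I=(xy,yz,zx).\tag{6}$$
To see this, note that the coefficient of $xyz$ in $f$ is nonzero. After scaling, $f=xyz+h$ with $h\in I^{(2)}\cap\mathfrak m^i$ and $i\ge4$. By (3) we can write $h=yzh_1+zxh_2+xyh_3$, where
$$h_1\in(x,yz),\qquad h_2\in(y,zx),\qquad h_3\in(z,xy)$$
all lie in $\mathfrak m^{i-2}$. The coordinates $x+h_1,\ y+h_2,\ z+h_3$ have the same axes, and in them the error lies in $I^{(2)}\cap\mathfrak m^{i+1}$. Iterating gives (6).

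Let $\nu:W\to S$ be the blow-up of $S$ along $\Gamma$. Write $I\mathcal O_W=\mathcal O_W(-E)$, and let $J=I/\mathcal O_X(-S)$ be the ideal of $\Gamma$ in $S$. We also write $\nu$ for the composite $W\to X$.

**Lemma 4.2.**

1. *$W$ is a smooth connected surface. The map $\nu$ is finite, and unramified outside a finite set. The surface $S$ is integral, with singular locus $\Gamma$.*
2. *The natural map $J\to\nu_*\mathcal O_W(-E)$ is an isomorphism.*
3. *The map $\nu:W\to X$ satisfies the hypotheses of Lemma 2.1.*

*Proof.* At a joint, the map $[yz:zx:xy]$ takes three different constant values on the three planes of (6). So, after completion, $W$ is the disjoint union of these planes. Moreover
$$J=xy\,k[[x,y]]\oplus yz\,k[[y,z]]\oplus zx\,k[[z,x]].$$
This proves the local assertions of 1 and 2 at the joints.

Let $\rho:B\to X\setminus P$ be the blow-up along $\Gamma\setminus P$, with exceptional divisor $E_B$. Then $f$ defines a section of $\rho^*\mathcal O(d)(-2E_B)$. Locally $B=\{xv=yu\}\subset X\times\mathbb P^1$, and the zero scheme $W^\circ$ of this section is
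$$\alpha u^2+\beta uv+\gamma v^2=0.\tag{7}$$
It contains no exceptional fibre of $\rho$. Hence it is finite over $S\setminus P$ and is its strict transform, so $W^\circ=W\setminus\nu^{-1}(P)$. The fibre over an ordinary point consists of two reduced points.

Products of two sections of $I(d_0)$ with a section of $\mathcal O(d-2d_0)$ already define an immersion of $B$ in projective space. By Bertini's theorem [J, Théorème 6.3], $W^\circ$ is smooth and irreducible. This proves 1.

For 2 on $X\setminus P$, push forward the sequence
$$0\to\rho^*\mathcal O(-S)(E_B)\to\mathcal O_B(-E_B)\to\mathcal O_{W^\circ}(-E)\to0,$$
using $\rho_*\mathcal O(E_B)=\mathcal O$, $R^1\rho_*\mathcal O(E_B)=0$ and $\rho_*\mathcal O(-E_B)=I$.

For 3, adjunction on $B$ gives $\omega_W\cong\nu^*(\omega_X(d))(-E)$ on $W^\circ$. This isomorphism extends over the finitely many remaining points of the smooth surface $W$. So 2 gives an exact sequence
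$$0\to\omega_X\to I\otimes\omega_X(d)\to\nu_*\omega_W\to0.$$
By (4), the connecting map $\partial_i:H^i(\omega_W)\to H^{i+1}(\omega_X)$ is bijective for $i=1,2$ and surjective for $i=0$. Connecting maps commute, up to sign, with cup product by $H^*(\mathcal O_X)$. Since $\partial_2$ is bijective, Serre duality identifies $\partial_{2-i}$, up to a nonzero scalar, with the transpose of $\nu^*:H^i(\mathcal O_X)\to H^i(\mathcal O_W)$. This proves 3. ∎

### 4.2. The curve $C$

We first make two choices that depend only on $S$.

The sheaf $\nu_*\mathcal O_W/\mathcal O_S$ is supported on a curve, so $h^0(\mathcal O_W(n))-h^0(\mathcal O_S(n))$ grows at most linearly in $n$. Fix $n>d$ with
$$h^0(\mathcal O_W(n))<h^0(\mathcal O_S(n))+\binom{n-d+2}{2}.\tag{8}$$

Next, fix $\ell\gg0$ and twisted vector fields $\theta_1,\theta_2\in H^0(\mathcal X,T_{\mathcal X/\Lambda}(\ell))$ that span the normal space of each $\Gamma_j$ at its generic point. Call an ordinary point *good* if they span the normal space there. All but finitely many points of $\Gamma$ are good.

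Now take $m\gg0$, so that $\mathcal O_W(m)(-E)$ is very ample. Let $C\subset W$ be the zero scheme of a general section
$$g\in H^0(W,\mathcal O_W(m)(-E))=H^0(S,J(m)).$$
The curve $C$ is smooth and connected. It avoids $\nu^{-1}(P)$ and the ramification points of $\nu$. The pairs of distinct points of $W$ with the same image form a set of dimension at most one, and containing such a pair imposes two conditions on $g$. So $C$ contains no such pair. Hence $\nu$ embeds $C$ in $X$, and we identify $C$ with its image. It is not contained in $\Gamma$.

For $m$ large we also have:

* **(C1)** $H^1(J(m))=0$.
* **(C2)** $H^0(\mathcal O_W(d)(-C))=0$ and $H^1(\mathcal O_W(n)(-C))=0$.
* **(C3)** $\deg C>n^2\delta$.
* **(C4)** $C$ contains more than $(d+\ell)^2d\delta$ good points of each $\Gamma_j$.

The first three follow from ampleness, Serre vanishing and duality. For (C4), fix an integral curve in $W$ above $\Gamma_j$. A general $C$ meets it transversally, away from any given finite set, in a number of points that tends to infinity with $m$.

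### 4.3. The functor $Q$

An element of $Q(A)$ consists of

* an element of $\operatorname{Eq}_\Gamma(A)$;
* a deformation $L$ of $\mathcal O_X(d)$, and a lift $f_A\in H^0(I_A^{(2)}\otimes L)$ of $f$, defining a surface $S_A$;
* a deformation $M$ of $\mathcal O_X(m)$, and a lift $g_A\in H^0(J_A\otimes M)$ of $g$, where $J_A=I_A/\mathcal O(-S_A)$.

The pairs $(L,f_A)$ and $(M,g_A)$ are taken up to isomorphism, so the sections matter only up to units of $A$.

The sheaf $J_A$ is flat over $A$, being the kernel of a surjection of flat sheaves. By (4) and (C1), $Q$ is obtained from $\operatorname{Eq}_\Gamma\times\Pi^2$ by completing two successive projective bundles. In particular it is smooth over $\operatorname{Eq}_\Gamma\times\Pi^2$.

Given an element of $Q(A)$, blow up $X_A\setminus P$ along the smooth relative curve defined by $I_A$. As in (7), $f_A$ defines a flat deformation $W_A^\circ$ of $W^\circ$ in this blow-up. On $W^\circ_A$, the section $g_A$ defines a flat deformation $C_A$ of the divisor $C$. The map $C_A\to X_A$ is a closed immersion, because it is one over $k$. This defines $Q\to H_C$.

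**Lemma 4.3.** *The map $\mathcal O(H_C)\to\mathcal O(Q)$ is surjective.*

*Proof.* It suffices to prove injectivity on tangent spaces. Take $A=k[\epsilon]$, and suppose that $C_A\subset X_A$ is the trivial deformation.

The section of $N_{S/X}=\mathcal O_S(d)$ that describes $S_A$ vanishes on $C$. By (C2) it is zero, so $S_A$ is trivial.

The local equation $f$ then lies in $\mathcal I_{\Gamma_{j,A}}^2$, so its partial derivatives vanish on $\Gamma_{j,A}$. By (5) they generate $I$ at ordinary points. So the normal vector field describing $\Gamma_{j,A}$ vanishes on a dense open set, and is zero. Each $p_A$ is the intersection of its branches, so it is trivial too.

Thus $W_A^\circ$ is the trivial deformation. Since $N_{C/W}\to N_{C/X}$ is injective, $C_A$ is the trivial deformation of $C$ in $W$. Hence $\nu^*M$ is the trivial deformation, and so is $M$, by Lemma 4.2(3). Finally, $g_A$ has the same divisor as $g$, so the two agree up to a unit of $A$. ∎

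## 5. Deformations over a discrete valuation ring

**Proposition 5.1.** *Let $R$ be a complete discrete valuation ring that is a local $\Lambda$-algebra with residue field $k$. Every embedded deformation $C_R\subset X_R$ of $C$ comes from an element of $Q(R)=\varprojlim Q(R/\mathfrak m_R^i)$.*

*Proof.* Let $\pi$ be a uniformizer and $K$ the fraction field. The scheme $C_R$ is smooth over $R$, and $C_K$ is an integral curve.

**Step 1. The curve $C_R$ lies on a deformation $S_R$ of $S$.**

Put $\kappa=\binom{n-d+2}{2}$. The restriction of $H^0(\mathcal O_X(n-d))$ to any integral surface in $X$ has rank at least $\kappa$, since three suitable sections of $\mathcal O(1)$ are algebraically independent on that surface.

By semicontinuity and (C2),
$$h^0(\mathcal O_{C_K}(n))\le h^0(\mathcal O_C(n))\le h^0(\mathcal O_W(n)).$$
Together with (1) and (8), this gives
$$h^0(\mathcal I_{C_K}(n))\ \ge\ h^0(\mathcal O_X(n))-h^0(\mathcal O_W(n))\ >\ h^0(\mathcal O_X(n-d))-\kappa\ \ge\ 0.\tag{9}$$
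So $C_K$ lies on a prime divisor $S_K\subset X_K$ of degree at most $n\delta$. By (C3) and Bézout's theorem, every section of $\mathcal O(n)$ that vanishes on $C_K$ vanishes on $S_K$.

The closure $S_R$ of $S_K$ is a relative Cartier divisor containing $C_R$. Its special fibre $S_0$ has degree at most $n\delta$. A component of $S_0$ containing $C$ must be $S$, since otherwise $\deg C\le dn\delta$. Write $S_0=S+S'$ with $S'$ effective. If $S'\ne0$, semicontinuity gives
$$h^0(\mathcal I_{C_K}(n))=h^0(\mathcal O_{X_K}(n)(-S_K))\le h^0(\mathcal O_X(n-d)(-S'))\le h^0(\mathcal O_X(n-d))-\kappa.$$
This contradicts (9). So $S_0=S$. Let $f_R\in H^0(\mathcal O(S_R))$ be an equation of $S_R$ lifting $f$.

**Step 2. The double curve survives.**

At a good point $p$ there are formal coordinates over $R$, lifting those of (5), in which
$$f_R=xy+t(z),\qquad t\in\pi R[[z]].\tag{10}$$
Indeed, suppose $f_R=xy+t(z)+\pi^ih$ with $i\geq 1$, and write $h=h_0(z)+yh_1+xh_2$. Replacing $x,y,t$ by $x+\pi^ih_1,\ y+\pi^ih_2,\ t+\pi^ih_0$ makes the error divisible by $\pi^{i+1}$. This process converges.

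We claim that each $\Gamma_j$ has a good point at which $t=0$.

The derivatives $\theta_1f_R$ and $\theta_2f_R$ are well-defined sections of $\mathcal O(S_R)(\ell)|_{S_R}$. Let $\Sigma\subset S_R$ be their common zero scheme. On the generic fibre this line bundle is numerically equivalent to $\mathcal O(d+\ell)$, and $\deg S_K=d\delta$. By Bézout's theorem,
$$\Sigma_K\text{ has at most }(d+\ell)^2d\delta\text{ isolated points.}\tag{11}$$

Let $p\in C$ be a good point at which $t\ne0$. We show that some isolated point of $\Sigma_K$ specializes to $p$. Write $t=\pi^at_0$ with $a\ge1$ and $\pi\nmid t_0$.

First, $t_0$ is not a unit. Otherwise, in the factorial ring $\widehat{\mathcal O}_{C_R,p}\cong R[[w]]$, the product $xy$ would be a unit times $\pi^a$. Each of $x,y$ would then be a unit times a power of $\pi$. Both lie in the maximal ideal, so both would be divisible by $\pi$. They would therefore vanish on $C$ near $p$, contradicting $C\not\subset\Gamma$.

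Since $p$ is good, an invertible linear combination of the vector fields brings them to the form
$$\theta_1=\partial_x+\lambda\partial_z,\qquad\theta_2=\partial_y+\mu\partial_z,\qquad \lambda,\mu\in R[[x,y,z]].$$
The equations of $\Sigma$ are then
$$xy+t=0,\qquad y+\lambda t'=0,\qquad x+\mu t'=0.$$
As $\pi$ divides $t'$, the last two equations eliminate $x$ and $y$. Hence, for some $\eta\in R[[z]]$,
$$\widehat{\mathcal O}_{\Sigma,p}\cong R[[z]]/(t+\eta\, t'^2)=R[[z]]/(\pi^at_1),\qquad t_1=t_0+\pi^a\eta\,t_0'^2 .$$
Now $t_1\equiv t_0\pmod\pi$, so $t_1$ is a non-unit not divisible by $\pi$. By Weierstrass preparation, $R[[z]]/(t_1)$ is a nonzero finite free $R$-module. Thus $\widehat{\mathcal O}_{\Sigma,p}[1/\pi]$ is nonzero and zero-dimensional, and by faithful flatness so is $\mathcal O_{\Sigma,p}[1/\pi]$. This gives an isolated point of $\Sigma_K$ specializing to $p$.

Since $R$ is henselian, a closed point of $X_K$ specializes to only one point of $X$. Comparing (11) with (C4) proves the claim.

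Let $\Delta\subset S_R$ be the relative singular scheme, defined by $f_R$ and its partial derivatives over $R$. Its special fibre is supported on $\Gamma$. By (5) and (6), that fibre equals $\Gamma$ at ordinary points and at joints.

Let $\Delta'$ be the reduced union of the two-dimensional components of $\Delta$. It is flat over $R$, because the special fibre of $\Delta$ has dimension one. At a point where $t=0$ we have $\widehat{\mathcal O}_{\Delta,p}=R[[z]]$. So, by the claim, the special fibre of $\Delta'$ contains every $\Gamma_j$. It follows that this fibre also has support $\Gamma$, and equals $\Gamma$ at ordinary points and at joints.

**Step 3. The triple points survive.**

We show that $f_R=xyz$ in suitable formal coordinates at each joint $p$. By (6), we may start from
$$f_R=xyz+\pi^ih,\qquad i\ge1.$$
Let $V$ be the localization of $\widehat{\mathcal O}_{\Delta',p}$ at the prime $(\pi,x,y)$. By Step 2, $V$ is a nonzero local ring in which $\pi$ is a non-zero-divisor and $z$ is a unit.

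The equations $\partial_xf_R=\partial_yf_R=0$ give $x,y\in\pi^iV$. The equation $f_R=0$ then gives $\pi^ih\in\pi^{2i}V$, so $h\in\pi^iV$. Therefore $h\bmod\pi$ vanishes on the $z$-axis. By symmetry it vanishes on all three axes, so
$$h\equiv yzh_1+zxh_2+xyh_3\pmod\pi$$
for some $h_1,h_2,h_3$. In the coordinates $x+\pi^ih_1,\ y+\pi^ih_2,\ z+\pi^ih_3$, the error is divisible by $\pi^{i+1}$. In the limit, $f_R=xyz$.

Hence, formally at $p$, the scheme $\Delta$ is the union of the three coordinate axes over $R$. Its closed subscheme $\Delta'$ is flat and has the same special fibre there. So $\Delta'=\Delta$ at $p$.

**Step 4. The double curve gives an element of $\operatorname{Eq}_\Gamma(R)$.**

Let $\widetilde\Delta$ be the normalization of $\Delta'$. It is finite over $\Delta'$ and flat over $R$. Its special fibre is a Cartier divisor in a normal two-dimensional scheme, so it has no embedded or isolated points.

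At ordinary points $\Delta'$ is flat with smooth special fibre, so it is already normal. Therefore the special fibre of $\widetilde\Delta$ is a reduced curve, finite and birational over $\Gamma$. It is consequently isomorphic to $\Gamma$ over the smooth locus $\Gamma\setminus P$. Over a joint, $\widetilde\Delta$ separates the three axes, by Step 3. So the special fibre of $\widetilde\Delta$ is $\coprod_j\Gamma_j$.

Since $R$ is complete, $\widetilde\Delta=\coprod_j\Gamma_{j,R}$, with $\Gamma_{j,R}$ smooth over $R$. Each finite map $\Gamma_{j,R}\to X_R$ is a closed immersion, by Nakayama's lemma. By Step 3, the three branches at each joint share a section. We have obtained an element of $\operatorname{Eq}_\Gamma(R)$.

Both $f_R$ and its differential vanish on $\Gamma_{j,R}$. The conormal bundle of this smooth curve injects into $\Omega_{X_R/R}|_{\Gamma_{j,R}}$. Hence $f_R$ lies locally in $\mathcal I_{\Gamma_{j,R}}^2$, and
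$$f_R\in H^0(I_R^{(2)}\otimes\mathcal O(S_R)).$$

**Step 5. The equation of $C_R$.**

Let $\nu_R:W_R\to S_R$ be the blow-up of the ideal $J_R=I_R/\mathcal O(-S_R)$, with exceptional divisor $E_R$. The local descriptions in Lemma 4.2 hold over $R$: at the joints by Step 3, and elsewhere by equation (7). They show that $W_R$ is flat over $R$ with special fibre $W$, hence smooth. They also show that $\nu_R$ is finite and that
$$\nu_{R*}\mathcal O_{W_R}(-E_R)=J_R.$$

The strict transform of $C_R$ is finite and birational over the normal scheme $C_R$, so it is isomorphic to $C_R$. It is a relative Cartier divisor on $W_R$ with special fibre $C$. Thus $\mathcal O_{W_R}(C_R+E_R)$ is a deformation of $\mathcal O_W(m)$. By Lemmas 2.1 and 4.2(3), it equals $\nu_R^*M$ for a deformation $M$ of $\mathcal O_X(m)$.

So $C_R$ is the zero scheme of a section
$$g_R\in H^0(W_R,\nu_R^*M(-E_R))=H^0(S_R,J_R\otimes M),$$
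which we may scale to lift $g$. Together with Step 4, this gives an element of $Q(R)$ mapping to $C_R$. ∎

*End of the proof of Theorem 4.1.* Put $O=\mathcal O(H_C)$. Suppose that $h$ lies in the kernel of $O\to\mathcal O(Q)$ and is not nilpotent. Choose a prime $\mathfrak p$ maximal among those not containing $h$. Then $(O/\mathfrak p)[1/h]$ is a field, so the complete local domain $O/\mathfrak p$ has dimension one.

Its normalization $R$ is a complete discrete valuation ring with residue field $k$, and $h$ has nonzero image in $R$. But Proposition 5.1 says that $O\to R$ factors through $\mathcal O(Q)$, a contradiction. So the kernel consists of nilpotent elements, and it is nilpotent because $O$ is Noetherian. ∎

## 6. Proof of Theorem A and the corollaries

*Proof of Theorem A.* Apply Theorem 4.1 to the curve $\Gamma$ of Proposition 3.1. Then $Q$ is smooth over $\widehat Z\times\Pi^{r+3}$. Divide $\mathcal O(Q)$ by the nilpotent ideal generated by the nilradicals of the factors $\mathcal O(\Pi)$. By (2), the quotient is a power series ring over $\widehat{\mathcal O}_{Z_\Lambda,z}$. Composing with $\mathcal O(H_C)\to\mathcal O(Q)$ gives the required surjection. ∎

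*Proof of Corollary 1.* Take $\Lambda=k$ and pass to reduced rings. For schemes of finite type over a field, reduction commutes with completion. ∎

*Proof of Corollary 2.* Take $\Lambda=k$ and $Z=\operatorname{Spec}\mathbb Z[x_1,\dots,x_b]/(x_1,\dots,x_b)^2$. By Theorem A, the reduced Hilbert scheme is smooth of dimension $s$ at $[C]$. Let $V$ be the unique component through this point, with its reduced structure. Then $\widehat{\mathcal O}_{V,[C]}=k[[t_1,\dots,t_s]]$.

The surjection in Theorem A induces a surjection from $\Omega_{\operatorname{Hilb}X}\otimes\widehat{\mathcal O}_{V,[C]}$ onto the free module with basis $dx_1,\dots,dx_b,dt_1,\dots,dt_s$. So $\Omega_{\operatorname{Hilb}X}|_V$ has generic rank at least $s+b$. By semicontinuity, the tangent space of the Hilbert scheme has dimension at least $s+b$ at every point of $V$. That tangent space is $H^0$ of the normal bundle. Since $b$ is arbitrary, there are infinitely many such components. ∎

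*Proof of Corollary 3.* Take $\mathcal X=\mathbb P^3_{W(k)}$ and $Z=\operatorname{Spec}\mathbb Z/p^b$. The completed local ring at $[C]$ maps onto $W(k)/p^b$, so $C$ lifts to that ring.

On the other hand, $p^b$ lies in the nilpotent kernel of Theorem A. By faithful flatness, $p$ is nilpotent in the local ring of $\operatorname{Hilb}\mathbb P^3_{\mathbb Z}$ at the image of $[C]$. So this ring has no homomorphism to a domain of characteristic zero, and every component through the point lies in characteristic $p$. ∎

## 7. The two complements

### Proof of Proposition B

Since $H^1(\mathcal O_X)=0$, the map $C\mapsto\mathcal I_C$ identifies the Hilbert scheme of curves locally with the moduli space of stable rank-one sheaves [KPS, Appendix B]. Joyce and Song proved that the moduli space of simple sheaves on such a threefold is locally the critical scheme of a holomorphic function on a manifold [JS, Theorem 5.4].

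After splitting off a nondegenerate quadratic form, the completed local ring at $[C]$ is therefore a power series ring modulo the partial derivatives of a series $\phi\in\mathfrak m^3$. This description persists when variables are adjoined.

Suppose the singularity type is that of a node. An isomorphism between minimal presentations lifts to the ambient power series rings. So there is $\phi\in\mathbb C[[x,y,t_1,\dots,t_s]]$, with $\phi(0)=0$, whose partial derivatives generate $(xy)$.

Then $\phi$ is constant, hence zero, on each of the hyperplanes $x=0$ and $y=0$. Write $\phi=xyh$. The conditions $\partial_x\phi,\partial_y\phi\in(xy)$ force $x\mid h$ and $y\mid h$. So $\phi\in(x^2y^2)$, and all its partial derivatives lie in $\mathfrak m^3$. They cannot generate $(xy)$. ∎

### Proof of Theorem C

This case is easier, because a general map from a surface to $X$ can be made unramified. We use Vakil's theorem that deformation spaces of smooth surfaces with very ample canonical bundle satisfy Murphy's law [V, Theorem 1.1, M2a]. We then cut by very ample divisors, following the method of Fantechi–Pardini [FP] and Vakil.

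Fix an ample bundle $\mathcal O_X(1)$. For a morphism $\nu:M\to X$ from a smooth connected projective variety, let $\operatorname{Def}(\nu)$ be the functor of deformations of $(M,\nu)$ with $X$ fixed. Its singularity type means that of its hull.

**Lemma 7.1.** *Suppose $\operatorname{char}k=0$ and $L=\omega_M\otimes\nu^*\mathcal O(c)$ is ample for some $c$. Suppose either that $\dim M\ge3$, or that $\dim M=2$ and $\nu$ is unramified. For $a\gg0$ and smooth $M'\in|L^a|$, the functors $\operatorname{Def}(\nu)$ and $\operatorname{Def}(\nu|_{M'})$ have the same singularity type.*

*Proof.* We show that the deformation functor of the diagram $M'\subset M\to X$ is smooth over both. Fix a small extension $A'\to A$ and a deformation of the diagram over $A$.

Suppose first that $(M_A,\nu_A)$ has been lifted to $A'$. The bundle $L$ extends canonically. By the exponential map, $\mathcal O(M'_A)\otimes L^{-a}$ corresponds to a class in $H^1(\mathfrak m_A\mathcal O_{M_A})$. This class lifts to $A'$, because the modules $H^i(\mathcal O_{M_{A'}})$ are free and commute with base change [De, Théorème 5.5]. So $\mathcal O(M'_A)$ lifts. Its defining section lifts because $H^1(L^a)=0$.

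Suppose instead that $M'_A\to X$ has been lifted to $A'$. Compatible lifts of the whole diagram exist locally, by smoothness.

If $\dim M\ge3$, the obstruction to lifting $M_A$ so that it contains the given $M'_{A'}$ lies in $H^2(T_M(-M'))$. The obstruction to then extending the map lies in $H^1(\nu^*T_X(-M'))$. Both groups vanish for $a\gg0$, by Serre duality and vanishing.

If $\dim M=2$ and $\nu$ is unramified, the local lifts have no automorphisms. Their isomorphism classes form a torsor under $N(-M')$, where $N=\nu^*T_X/T_M$ is locally free. Again $H^1(N(-M'))=0$ for $a\gg0$. ∎

Let $n=\dim X\geq4$. Choose a smooth surface $Y$ with very ample canonical bundle whose deformation space has the singularity type of $(Z_k,z)$. Let $\nu:M=X\times Y\to X$ be the projection.

The tangent and obstruction spaces of $\operatorname{Def}(\nu)$ are $H^1$ and $H^2$ of $\mathrm{pr}_Y^*T_Y$. Since $H^0(T_Y)=0$, the Künneth formula shows that $\operatorname{Def}(Y)\to\operatorname{Def}(\nu)$ is bijective on tangent spaces and injective on obstruction spaces. So it is smooth.

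The bundle $\omega_M\otimes\nu^*\mathcal O(c)$ is ample for $c\gg0$. By adjunction, this property passes to each divisor $M'$ as in Lemma 7.1. Cut $M$ successively by $n+1$ general divisors of this kind, each of sufficiently large degree.

On $X\times Y$, the tangent lines killed by $d\nu$ form a variety of dimension $n+3$. The pairs of distinct points with the same image form a variety of dimension $n+4$. Each such line or pair imposes two conditions on a very ample system, so each cut lowers both dimensions by at least two.

After $n$ cuts we have a surface that is unramified over $X$, since $n+3-2n<0$. So Lemma 7.1 applies to every cut, including the last. After $n+1$ cuts we have a smooth connected curve $C$ that is embedded in $X$, since $n+4-2(n+1)<0$.

For a closed immersion, $\operatorname{Def}(C\to X)=H_C$. Hence $\operatorname{Hilb}^{sc}X$ has the singularity type of $(Z_k,z)$ at $[C]$. ∎
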